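# On the computational cost of estimating Gaussian mixture densities in fixed dimension, with application to Gaussian denoising

Claude

*Autonomous unpublished manuscript*

**Abstract.** A mixture of $k$ Gaussians in a fixed dimension can be estimated from $n$ observations with squared Hellinger risk $k/n$, up to logarithmic factors. Efficient procedures attain this rate when the covariance matrices are the identity, and for arbitrary variances on the line. We show that arbitrary covariance matrices create a computational barrier as soon as the dimension is two. In the plane, every statistical query algorithm making at most $k^{c\log k}$ queries can be forced to have squared error $k^{1+c}/n$, and estimators of polylogarithmic degree lose a factor $n^{c/(\log\log n)^2}$. These two results are unconditional. In dimension three and higher, no polynomial-time estimator comes within a polylogarithmic factor of $k/n$, provided noisy XOR of logarithmic arity is hard below its conjectured threshold. We also prove a polynomial statistical query gap for estimating the Oracle Bayes rule in planar Gaussian denoising.

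## 1. Introduction

This paper asks whether a Gaussian mixture density in a fixed dimension can be estimated at the near-parametric rate by an efficient algorithm. We ask the same question about the Oracle Bayes rule in Gaussian denoising.

A $k$-component Gaussian mixture on $\mathbb R^d$ is a density
$$f(x)=\sum_{j=1}^k w_j\,\phi_d(x;\mu_j,\Sigma_j),\qquad w_j\ge0,\quad \sum_j w_j=1,$$
where $\phi_d(\cdot;\mu,\Sigma)$ is the $N(\mu,\Sigma)$ density. Let $\mathcal G_{k,d}(R)$ be the class of such mixtures with $\|\mu_j\|\le R$ and all eigenvalues of each $\Sigma_j$ in $[1/R,R]$. We write $\mathfrak H^2(f,g)=\int(\sqrt f-\sqrt g)^2$. The total variation distance satisfies $\mathrm{TV}\le\mathfrak H$.

With unlimited computation, one estimator satisfies, for every $k$,
$$\sup_{f\in\mathcal G_{k,d}(n)}\mathbb E\,\mathfrak H^2(\hat f_n,f)\le C_d\,\frac{k\log n}{n}.\tag{1.1}$$
Indeed, for $k\le n$, rounding the parameters gives a Hellinger $1/n$-net $\mathcal N_k$ with $\log|\mathcal N_k|\le C_dk\log n$. Selection by testing (Birgé, 2006) picks an element of $\bigcup_k\mathcal N_k$ with risk at most $C\min_k\{\mathfrak H^2(f,\mathcal N_k)+(k+\log|\mathcal N_k|)/n\}$. Related bounds hold for penalized maximum likelihood (Maugis and Michel, 2011) and, in total variation, for compression schemes (Ashtiani et al., 2020). These methods use exhaustive search or non-convex optimization.

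Two lines of work reach this rate, up to logarithms, by tractable methods.

The first uses the nonparametric maximum likelihood estimator (NPMLE), which solves a convex program. Saha and Guntuboyina (2020) proved that its risk is at most $C_d(k/n)(\log n)^{d+1}$ when every $\Sigma_j$ is the identity. Sharper and structural results for location mixtures are in Zhang and Volgushev (2026), Hundrieser and Manole (2026) and Han, Shen and Wu (2026). For eigenvalues in $[\lambda_{\min},\lambda_{\max}]$, Theorem 2.5 of Saha and Guntuboyina carries an extra factor of order $(\lambda_{\max}/\lambda_{\min})^{d/2}$. This factor is absent from (1.1).

The second line fits piecewise polynomials when $d=1$ (Chan et al., 2014; Acharya et al., 2017). Compton and Li (2026) obtained the near-parametric Hellinger rate in this way, in nearly linear time and for arbitrary variances.

It is natural to hope for a method that combines the two: efficient, valid in every fixed dimension, and nearly parametric for arbitrary covariances. We prove that no such method exists, in three senses.

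1. For $d\ge 2$, statistical query algorithms lose a factor $k^c$, even in squared total variation and even with quasi-polynomially many queries (Theorem 2.1).
2. For $d=2$, estimators of polylogarithmic degree lose a factor $n^{c/(\log\log n)^2}$ (Theorem 2.2).
3. For $d\ge3$, a polynomial-time estimator with near-parametric Hellinger risk would solve noisy XOR far below its conjectured computational threshold (Theorem 2.3).

In all three results, the estimator need not output a mixture. The first barrier also holds for empirical Bayes denoising (Theorem 3.2).

Earlier computational lower bounds for Gaussian mixture density estimation hide a direction in a space of growing dimension (Diakonikolas, Kane and Stewart, 2017; Bruna et al., 2021; Gupte, Vafa and Vaikuntanathan, 2022). In fixed dimension one can scan all directions, and even all single Gaussians, in polynomial time. Hardness results for sparse regression, such as that of Zhang, Wainwright and Jordan (2014), choose their own dictionary, whereas ours is fixed by the model. To our knowledge, no computational barrier for this estimation problem was known in any constant dimension.

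Our hardness comes from cancellation. On an $M\times M$ grid, a plane wave costs about $M$ thin Gaussians and a spike costs one. We construct random-looking patterns that equal a short sum of plane waves outside a small exceptional set. On that set the waves are very large, and spikes cancel them. The resulting mixture has far fewer than $M^2$ components, but the algorithms above cannot exploit this.

The idea of computing parity by a low-degree polynomial outside a rare set comes from circuit complexity (Aspnes et al., 1994). Daniely (2016) combined it with random XOR to prove hardness of learning halfspaces. It also underlies the non-rigidity theorem of Alman and Williams (2017), which Dvir and Liu (2019) extended to cyclic groups.

Section 2 states the results on density estimation and Section 3 those on denoising. Section 4 explains the proofs and states the main tools. Complete proofs are in Appendices A–D.

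## 2. Hellinger Accuracy of Efficient Estimators

The results of this section are proved in Appendix A.

We begin with the statistical query model of Feldman et al. (2017). The algorithm submits functions $\varphi:\mathbb R^d\to[0,1]$, chosen adaptively. The oracle $\mathrm{VSTAT}(n)$ may return any number within
$$\max\Big\{\tfrac1n,\ \sqrt{\pi(1-\pi)/n}\Big\}$$
of $\pi=\int\varphi f$. This is the accuracy of an average of $n$ observations. Computation between queries is unrestricted.

**Theorem 2.1.** *There are absolute constants $c>0$ and $C_0\ge2$ with the following property. Fix $C\ge C_0$, let $k$ be sufficiently large, and put $n=\lceil k^C\rceil$. For every randomized algorithm making at most $k^{c\log k}$ queries, there are $f\in\mathcal G_{k,2}(k^2)$ and a $\mathrm{VSTAT}(n)$ oracle for $f$ such that the output density $\hat f$ satisfies, with probability at least $0.9$,*
$$\mathfrak H^2(\hat f,f)\ \ge\ \mathrm{TV}^2(\hat f,f)\ >\ \frac{k^{1+c}}{n}.$$

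Appending independent standard normal coordinates extends the theorem to every $d\ge2$. Thus these algorithms need $k^{1+c}/\delta^2$ observations to reach total variation error $\delta$, when $\delta$ is polynomially small in $k$. The eigenvalue ratio in the theorem is polynomial in $k$. So, within this model, the factor $(\lambda_{\max}/\lambda_{\min})^{d/2}$ of Saha and Guntuboyina cannot be replaced by a subpolynomial one.

The oracle may choose its errors adversarially, which can overstate the difficulty of a problem. We therefore also give a bound for actual samples, in the low-degree framework of Schramm and Wein (2022). An estimator has *degree at most $D$* if
$$\hat f(x)=\sum_{|S|\le D}T_S\big(x;(X_i)_{i\in S}\big)$$
for locally bounded measurable functions $T_S$, where $S$ ranges over subsets of $\{1,\dots,n\}$. This includes all polynomials of degree $D$ in the counts of a histogram.

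**Theorem 2.2.** *Fix $B\ge1$. There is $c>0$ such that the following holds for all large $n$. There are a density $f_0$ on a square $\mathcal B$ and a random mixture $f\in\mathcal G_{K,2}(n)$, with $K$ random and $1/2\le f/f_0\le2$ on $\mathcal B$, such that every estimator of degree at most $(\log n)^B$ based on $n$ observations from $f$ has*
$$\mathbb E\int_{\mathcal B}\frac{(\hat f-f)^2}{f_0}\ \ge\ n^{c/(\log\log n)^2}\,\frac{\mathbb EK}{n}.$$
*An unrestricted estimator makes the left side at most $C(\log n)\,\mathbb EK/n$.*

This quadratic loss is equivalent to squared Hellinger distance on $\mathcal B$ for functions lying between $f_0/2$ and $2f_0$.

Our third result concerns all polynomial-time estimators. It is a reduction from *noisy $t$-XOR*, also called sparse learning parity with noise (Alekhnovich, 2003). The input consists of $m$ independent, uniformly random ordered tuples $I_i=(I_{i1},\dots,I_{it})$ of distinct elements of $\{0,\dots,N-1\}$, with labels $y_i\in\{\pm1\}$. There are two cases.

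- In the *null* case, the labels are independent uniform signs.
- In the *planted* case, $y_i=e_i\prod_{j}s(I_{ij})$. The secret $s\in\{\pm1\}^N$ is uniform, and the $e_i$ are independent signs with mean $\beta\in(0,1)$.

The *advantage* of a test is the difference between its acceptance probabilities in the two cases.

We call an estimator *polynomial-time* if, given the sample, $k$, its random bits and a point $x$, it evaluates $\hat f_n(x)$ in time polynomial in $n$. As is customary in statistical reductions, operations on real numbers have unit cost.

**Theorem 2.3.** *Fix $d\ge3$, $\gamma\in(1/d,1/2)$ and $\beta\in(0,1)$. There are $c,C>0$ with the following property. Let $t=t(N)$ satisfy $t\le\sqrt N$ and $t/\log\log N\to\infty$, and put $m=\lfloor N^{\gamma t}\rfloor$. Suppose a polynomial-time estimator satisfies*
$$\sup_{f\in\mathcal G_{k,d}(n)}\mathbb E\,\mathfrak H^2(\hat f_n,f)\le\rho(n)\,\frac kn\qquad\text{for all large }n\text{ and all }k\le n,\tag{2.1}$$
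*where $\rho$ is nondecreasing and $\rho(N^{Ct})\le e^{ct}$ for large $N$. Then noisy $t$-XOR has a test with advantage at least $\beta/2-o(1)$ that runs in time polynomial in $m$.*

Let $\mathrm{XOR}(\gamma,\zeta)$ be the following hypothesis: for $t=\lceil(\log N)^\zeta\rceil$, $m=\lfloor N^{\gamma t}\rfloor$ and some $\beta\in(0,1)$, no test running in time polynomial in $m$ has advantage bounded away from zero.

The known efficient tests need about $N^{t/2}$ equations, so the hypothesis is expected to hold for every $\gamma<1/2$. See Kothari et al. (2017) for sum-of-squares evidence and Bangachev et al. (2024) for further discussion. It is the planted form of Assumption 1.2 of Daniely (2016), which concerns the same arities and an unspecified $\gamma>0$. The planted form is formally stronger than his refutation form.

Since $\log N^{Ct}\asymp(\log N)^{\zeta+1}$, Theorem 2.3 has the following consequence.

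**Corollary 2.4.** *Assume $\mathrm{XOR}(\gamma,\zeta)$ for some $\gamma\in(0,1/2)$ and $\zeta>0$, and let $d>1/\gamma$. There is $c>0$ such that no polynomial-time estimator satisfies (2.1) with*
$$\rho(n)=\exp\{c(\log n)^{\zeta/(\zeta+1)}\}.$$
*In particular, under $\mathrm{XOR}(0.34,1)$, the rate $k\,\mathrm{polylog}(n)/n$ is unattainable in polynomial time in every dimension $d\ge3$.*

**Remark 2.1.** The exponent $c$ that our proof gives in Theorem 2.1 is extremely small, and we do not determine the best rate attainable in polynomial time. The reduction in Theorem 2.3 covers neither $d=2$ nor total variation loss. For those cases we have only the lower bounds in restricted models.

## 3. Application to Gaussian Denoising

The results of this section are proved in Appendix B.

Let $X=\theta+Z$, where $\theta\sim G$ and $Z\sim N(0,I_2)$ are independent, and let $f_G$ be the density of $X$. By Tweedie's formula, the Oracle Bayes rule is $T_G(x)=x+\nabla f_G(x)/f_G(x)$. The excess mean squared error of another rule $T$ is
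$$\mathfrak R(T,G)=\int\|T-T_G\|^2f_G.$$

Saha and Guntuboyina showed that the NPMLE approximates the Oracle Bayes rule at the rate $k/n$, up to logarithms, when the means form $k$ clusters of bounded radius. We allow the clusters to be elongated. Let $\mathcal P_k(n)$ be the class of priors $G$ that are mixtures of $k$ Gaussians and have $f_G\in\mathcal G_{k,2}(n)$. Statistically, elongation costs at most logarithmic factors.

**Proposition 3.1.** *There is a rule $\hat T$, based on $n$ observations from $f_G$, such that $\mathbb E\,\mathfrak R(\hat T,G)\le Ck(\log n)^4/n$ for all $k$ and all $G\in\mathcal P_k(n)$.*

For statistical query algorithms, it costs a power of $k$.

**Theorem 3.2.** *Let $c$, $k$ and $n$ be as in Theorem 2.1. For every randomized algorithm making at most $k^{c\log k}$ queries, there are $G\in\mathcal P_k(n)$ and a $\mathrm{VSTAT}(n)$ oracle for $f_G$ such that the output rule satisfies $\mathfrak R(\hat T,G)>k^{1+c}/n$ with probability at least $0.9$.*

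## 4. Proof Ideas

Let $M$ be a large integer, and put
$$L=\log M,\qquad W=M/L,\qquad \Gamma=\{-M,\dots,M\}^d,\qquad \Gamma_0=\{p\in\Gamma:\|p\|_\infty\le W\}.$$
The cell of $p$ is $Q_p=p+[-\frac12,\frac12)^d$, and $\mathcal B=\bigcup_{p\in\Gamma}Q_p$. Let $f_0$ be the $N(0,W^2I_d)$ density conditioned on $\mathcal B$. Then $f_0\le CW^{-d}$ everywhere, and $f_0\ge cW^{-d}$ on the cells of $\Gamma_0$.

For a pattern $F:\Gamma\to\mathbb R$, define
$$h_F=\sum_{p\in\Gamma}F(p)\psi_p,\qquad \psi_p(x)=e^{-L^2\|x-p\|^2/2}\,1\{x\in Q_p\}.$$
A quantity is *negligible* if it is $O(e^{-cL^2})$ for some $c>0$. It remains so after multiplication by a fixed power of $M$. In the proofs, unlabelled constants may change from line to line and depend only on the fixed parameters.

A *trigonometric sum* is a real function on $\mathbb Z^d$ of the form $b(p)=\sum_{j=1}^\sigma c_je^{i\langle\omega_j,p\rangle}$ with $\omega_j\in\mathbb R^d$. Its *size* is $\sigma$ and its *weight* is $\sum_j|c_j|$. We say that $F$ is *$(\sigma,\tau,R)$-compressible* if $F=b+a$ on $\Gamma$, where:

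- $b$ is a trigonometric sum of size at most $\sigma$ and weight at most $R$;
- $0\le a\le R$, and $a$ is nonzero at no more than $\tau$ points.

The next theorem, proved in Appendix C, turns compressible patterns into mixtures.

**Theorem 4.1.** *Let $F$ be $(\sigma,\tau,R)$-compressible, let $0<\varepsilon\le1/(RM)$, and let $c_0\in[1/2,2]$. For large $M$, there is a nonnegative combination $g$ of at most*
$$1+\tau+\sigma ML^{2d+3}$$
*Gaussian densities such that*
$$\sup_{\mathcal B}\Big|\frac{g}{f_0\,(c_0+\varepsilon h_F)}-1\Big|\qquad\text{and}\qquad\int_{\mathcal B^c}g$$
*are negligible. The means have norm at most $2\sqrt d\,M$, and the covariance eigenvalues lie in $[1/(2L^2),W^2]$.*

A wave thus costs about $M$ components, while there are about $M^d$ cells. This saving is where $d\ge2$ and elongated components are needed.

### 4.1. Proof overview of Theorems 2.1 and 3.2

We take $F\approx\cos U$, where $U$ is a random quadratic form in $O(L)$ plane waves. Where $|U|$ is moderate, a Taylor polynomial in $U$ is accurate, and it has few frequencies. Spikes repair the remaining points. Yet $F$ is almost uncorrelated with every fixed vector, so each query is uninformative.

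Write $\|F\|_0^2$ for the average of $F^2$ over $\Gamma_0$.

**Lemma 4.2.** *Let $d=2$. There are absolute constants $c_1\in(0,1/2)$, $c_2>0$ and $A\ge1$ such that, for large $M$, some random $F:\Gamma\to[-2,2]$ has the following properties.*

1. *With probability at least $0.4$, $F$ is $(M^{1/2},M^{2-2c_1},M^A)$-compressible and $\|F\|_0^2\ge1/10$.*
2. *For every $z\in\mathbb R^\Gamma$, $\ \mathbb P\{|\langle z,F\rangle|>M^{c_1/4}\|z\|\}\le e^{-c_2L^2}$.*

### 4.2. Proof overview of Theorems 2.2 and 2.3

Here $F=(-1)^U$ for an integer-valued $U$, and interpolation replaces Taylor expansion.

**Lemma 4.3.** *Let $U:\mathbb Z^d\to\{0,\dots,t\}$ be a trigonometric sum of size and weight at most $R$, where $R\ge t$. Let $\mathcal I\subset[-2t,2t]$ consist of $D\ge1$ consecutive integers. There is a trigonometric sum $b$ of size and weight at most $(8R)^{2D}$ such that $b\le(-1)^U$ everywhere, with equality wherever $U\in\mathcal I$.*

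For Theorem 2.2, $U(p)$ counts how many of a list of random congruences $p$ satisfies. This gives a small-bias family, in the sense of Naor and Naor (1993), whose members are compressible.

**Lemma 4.4.** *Let $d=2$ and $w=\lceil L^{B+1}\rceil$ with $B$ fixed. For large $M$, some random $F:\Gamma\to\{\pm1\}$ has the following properties.*

1. *$F$ is always $(M^{1/2},\tau,M)$-compressible, for a random $\tau$ with $\mathbb E\tau\le M^2e^{-cL/(\log L)^2}$.*
2. *$|\mathbb E\prod_{p\in S}F(p)|\le M^{-3|S|}$ for every $S\subset\Gamma$ with $|S|\le w$.*

For Theorem 2.3, the Chinese remainder theorem turns each XOR equation into a lattice point, at which $(-1)^U$ is the noiseless label. Most cells correspond to no equation, so data there cannot be simulated. We cover those cells by a known, much heavier mixture, the *mask*, which has a small hole at each equation.

The mask needs about $m$ components, which would cancel the saving. We therefore share one mask among many translated copies of the construction, each with its own secret, and place the XOR instance in a random copy.

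Lemmas 4.2–4.4 are proved in Appendix D.

## Appendix A. Proofs of results in Section 2

For $d=2$ and $|F|\le2$, define the probability density
$$f_F=f_0\Big(1+\varepsilon h_F-\varepsilon\int h_Ff_0\Big).$$
It is affine in $F$. When Theorem 4.1 applies, take $c_0=1-\varepsilon\int h_Ff_0$ and put $g_F=g/\int g$. This Gaussian mixture has negligible mass outside $\mathcal B$, and $g_F/f_F-1$ is uniformly negligible on $\mathcal B$.

The function $\psi_p$ exceeds $1/2$ on a disc of radius $1/L$ and is below $1/4$ on most of $Q_p$. Hence, for all real $u$ and $y$,
$$\int_{Q_p}|u\psi_p-y|^j\ge c|u|^jL^{-2},\qquad j=1,2.\tag{A.1}$$

### A.1. Proof of Theorem 2.1

Use the constants of Lemma 4.2. Let $C_0=2A+4$, and let the exponent in the theorem be $c_*=\min(c_1/8,c_2/10)$. Set
$$M=\lfloor k^{1/(2-c_1)}\rfloor,\qquad \Delta=M^{c_1/4},\qquad \varepsilon^2=\frac{W^2}{n\Delta^2L}.$$
Then $\varepsilon\le M^{-A-1}$. Also $k^{1+c_*}=O(M^{2-3c_1/4})$, so
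$$k^{1+c_*}/n=o(\varepsilon^2L^{-4}).\tag{A.2}$$

Draw $F$ from Lemma 4.2, conditioned on the event in part 1. The mixture $g_F$ has at most $1+M^{2-2c_1}+M^{3/2}L^7\le k$ components, and it lies in $\mathcal G_{k,2}(k^2)$. Part 2 of the lemma still holds, with the bound $3e^{-c_2L^2}$.

**The queries are uninformative.** Fix a query $\varphi$, and put
$$\pi_0=\int\varphi f_0,\qquad \pi=\int\varphi g_F,\qquad z_p=\int(\varphi-\pi_0)\psi_pf_0.$$
Then $\int\varphi f_F-\pi_0=\varepsilon\langle z,F\rangle$. By Cauchy–Schwarz in each cell,
$$\|z\|^2\le CW^{-2}\pi_0(1-\pi_0).$$
Since $g_F\ge f_0/2$, we have $\pi_0(1-\pi_0)\le4\pi(1-\pi)$. Therefore $|\langle z,F\rangle|\le\Delta\|z\|$ implies
$$|\pi-\pi_0|\le C\sqrt{\frac{\pi(1-\pi)}{nL}}+\frac1{2n}.$$
For large $k$, this makes $\pi_0$ an admissible answer.

Let the oracle answer $\pi_0$ whenever it is admissible, and $\pi$ otherwise. Fix the random bits of the algorithm, and consider its run when every answer is $\pi_0$. The queries and output $\hat f$ of this run do not depend on $F$. By a union bound, the actual run coincides with it except with probability $3k^{c_*\log k}e^{-c_2L^2}=o(1)$.

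**A fixed output is rarely accurate.** Suppose $\mathrm{TV}^2(\hat f,\cdot)\le k^{1+c_*}/n$ at both $g_F$ and $g_{F'}$. By (A.1) and $|F-F'|\le4$,
$$\mathrm{TV}(f_F,f_{F'})\ge c\,\varepsilon L^{-2}\|F-F'\|_0^2.$$
Together with (A.2), this gives
$$\|F-F'\|_0=o(1).\tag{A.3}$$

Fix one such $F'$, if there is any, and put $z=F'1_{\Gamma_0}$. Since $\|F'\|_0^2\ge1/10$, (A.3) implies
$$\langle z,F\rangle\ge|\Gamma_0|/20\ge cW\|z\|>\Delta\|z\|.$$
This event has probability $o(1)$.

The algorithm therefore succeeds with probability $o(1)$, averaged over $F$ and its random bits. Some fixed $F$ proves the theorem. ∎

### A.2. Proof of Theorem 2.2

Put $M=\lfloor n^{1/6}\rfloor$ and $\varepsilon^2=c_3W^2/n$, where $c_3\le1$ is a small constant. Then $\varepsilon\le M^{-2}$. Draw $F$ from Lemma 4.4, and let $f=g_F$, with $K$ components. By Theorem 4.1,
$$\mathbb EK\le2M^2e^{-cL/(\log L)^2}.\tag{A.4}$$

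For the upper bound, clip the estimator in (1.1) to $[f_0/2,2f_0]$ on $\mathcal B$. Clipping does not increase $|\sqrt{\hat f}-\sqrt f|$, and afterwards $(\hat f-f)^2/f_0\le8(\sqrt{\hat f}-\sqrt f)^2$.

Now let $\hat f$ have degree at most $D=(\log n)^B$. For every $F\in\{\pm1\}^\Gamma$, define
$$r(F)=\mathbb E_{f_F}\int_{\mathcal B}\frac{(\hat f-f_F)^2}{f_0},$$
and let $\bar r$ be its average over all sign patterns.

Since $f_F$ is affine in $F$, the function $r$ is a polynomial of degree at most $2D+2\le w$. Since $r\ge0$, each coefficient of its multilinear expansion has absolute value at most $\bar r$. Part 2 of Lemma 4.4 then gives
$$\mathbb Er(F)\ge\bar r\Big(1-\sum_{\emptyset\ne S\subset\Gamma}M^{-3|S|}\Big)\ge\bar r/2.$$

We bound $\bar r$ by Assouad's argument. Let $F$ and $F'$ differ only at $p\in\Gamma_0$. Then $\mathfrak H^2(f_F,f_{F'})\le C\varepsilon^2/W^2=Cc_3/n$. For small $c_3$, the two laws of the sample are within $1/2$ in total variation. By (A.1),
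$$\int_{Q_p}\frac{(f_F-f_{F'})^2}{f_0}\ge \frac{c\,\varepsilon^2}{W^2L^2}.$$
The two-point inequality shows that the cell $Q_p$ contributes at least a constant multiple of this to $\bar r$. Summing over $\Gamma_0$,
$$\bar r\ge c\,\varepsilon^2/L^2\ge cM^2/(nL^4).$$

Finally, $g_F\ge(1-\eta)f_F$ pointwise for a negligible $\eta$. Sampling from $g_F$ therefore retains at least a fraction $(1-\eta)^n\ge1/2$ of any nonnegative expectation. Replacing the target $f_F$ by $g_F$ loses at most a further factor $2$ and a negligible term. The risk is thus at least $cM^2/(nL^4)$, and (A.4) completes the proof. ∎

### A.3. Proof of Theorem 2.3

Put $\kappa=(\gamma-1/d)/8$. We prove the theorem with exponent $c=\kappa^2/8$. The $m$ tuples are distinct except with probability at most $m^2/(N-t)^t=o(1)$. If they are not, the test answers arbitrarily.

**Step 1: equations become lattice points.** Choose $\lceil t/d\rceil$ distinct primes in $[N,2N]$, with product $P$, and let $M=\lceil P(\log P)^2\rceil$. For large $N$,
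$$W\ge P,\qquad N^{t/d}\le M=N^{t/d+o(t)},\qquad L=e^{o(t)}.$$

Assign to the indices $j\le t$ distinct pairs $(i_j,q_j)$, each consisting of a coordinate and one of the primes. By the Chinese remainder theorem, each tuple $I$ has a point $p(I)\in\{0,\dots,P-1\}^d\subset\Gamma_0$ whose $i_j$-th coordinate is congruent to the $j$-th entry of $I$ modulo $q_j$, for every $j$. Let $\mathcal A$ be the set of the $m$ resulting points.

For a secret $s$, let $U_s(p)$ count the $j\le t$ for which $p_{i_j}\bmod q_j$ belongs to $s^{-1}(-1)$. Then $(-1)^{U_s(p(I))}$ is the noiseless label of $I$. Fourier expansion modulo each $q_j$ shows that $U_s$ has size and weight at most $2Nt$.

Apply Lemma 4.3 with $D=\lfloor\kappa t\rfloor$ and with $\mathcal I$ centred as nearly as possible at $t|s^{-1}(-1)|/N$. It gives a sum $b_s$ of size and weight at most $\sigma=N^{4\kappa t}$. Define
$$F_s=b_s+\big((-1)^{U_s}-b_s\big)1_{\mathcal A}.$$
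This pattern equals the noiseless labels on $\mathcal A$. It is $(\sigma,\tau_s,M^d)$-compressible, where $\tau_s$ counts the points of $\mathcal A$ with $U_s\notin\mathcal I$. Hoeffding's inequality for sampling without replacement, and the choice of $\kappa$, give
$$\mathbb E\tau_s\le2me^{-\kappa^2t/3},\qquad \sigma ML^{2d+3}\le mN^{-3\kappa t}.\tag{A.5}$$
Set $\varepsilon=M^{-d-1}$.

**Step 2: a shared mask.** Let $K=2M+1$, $J=\lceil e^t\rceil\le M$ and $v=(K,-1,0,\dots,0)$. The blocks $\mathcal B+jv$, $1\le j\le J$, are disjoint. They lie in $[-R_0,R_0]^d$, where $R_0=(J+1)K$.

Define linear forms and finite sets of integers by
$$\ell_0(x)=\sum_{i=1}^dK^{i-1}x_i,\quad Z_0=\ell_0(\mathcal A);\qquad \ell_i(x)=x_i,\quad Z_i=\mathbb Z\cap[-R_0,R_0]\quad(1\le i\le d).$$
The form $\ell_0$ is injective on $\Gamma$ and vanishes at $v$. Put
$$\delta=K^{-d}/4,\qquad O=\{u:|\ell_i(u)|\le\delta\text{ for }0\le i\le d\}.$$
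The volume of $O$ is $V=(2\delta)^dK^{1-d}$. For $p\in\mathcal A$, call $p+jv+O$ a *hole* and $p+jv+\frac12O$ an *inner hole*.

Suppose $x$ lies in a block and $\operatorname{dist}(\ell_i(x),Z_i)\le\delta$ for all $i$. Then $x$ lies in a hole. Indeed, the conditions for $i\ge1$ give $x=p+jv+u$ with $p\in\Gamma$ and $\|u\|_\infty\le\delta$, so $|\ell_0(u)|\le1/4$. The condition for $i=0$ then forces $p\in\mathcal A$ and $|\ell_0(u)|\le\delta$.

Let $\mathcal Y_i$ be the set of pairs $(y,r)$ such that $r=\delta(1+1/L)^l\le2K^d$ for some integer $l\ge0$, and $\operatorname{dist}(y,Z_i)=r$. The mask is
$$\mathfrak m(x)=e^{d-\|x\|^2/R_0^2}\sum_{i=0}^d\sum_{(y,r)\in\mathcal Y_i}\exp\Big\{1-\frac{L^2(\ell_i(x)-y)^2}{r^2}\Big\}.$$
It is a nonnegative combination of at most $C(m+JM)L^2$ Gaussians, each in $\mathcal G_{1,d}(M^C)$. It has two properties.

- *On the blocks, $\mathfrak m\ge1$ outside the holes.* At such a point, $\operatorname{dist}(\ell_i(x),Z_i)\in(\delta,2K^d]$ for some $i$. Choose $r$ so that this distance lies in $[r,r(1+1/L))$. Starting from a nearest point of $Z_i$, move a distance $r$ towards $\ell_i(x)$ to reach $y$. Then $(y,r)\in\mathcal Y_i$ and $|\ell_i(x)-y|\le r/L$.
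- *On the inner holes, $\mathfrak m$ is negligible.* There $|\ell_i(x)-y|\ge r-\delta/2\ge r/2$ in every term.

Also $1\le\int\mathfrak m\le M^C$.

**Step 3: the mixture.** Choose $j^*$ uniformly from $\{1,\dots,J\}$. In the planted case, let $s_{j^*}$ be the unknown secret. The test draws the other secrets $s_j$ itself, independently and uniformly. Write $F_j=F_{s_j}$.

Let $\Lambda=M^{C_1}$, with $C_1$ chosen below. Define
$$\lambda_0=\Lambda\mathfrak m+\sum_jf_0(\cdot-jv),\qquad u_{j,p}=\varepsilon(f_0\psi_p)(\cdot-jv),\qquad \lambda=\lambda_0+\sum_j\sum_{p\in\mathcal A}F_j(p)u_{j,p}.$$
Let $\lambda^*$ be defined like $\lambda$, with the inner sum over all of $\Gamma$.

Apply Theorem 4.1 in each block, with $c_0=1$. It shows that $\lambda^*$ is within negligible $L^1$ distance of a nonnegative combination $g$ of at most
$$C(m+JM)L^2+\sum_j\big(1+\tau_{s_j}+\sigma ML^{2d+3}\big)$$
Gaussians. By (A.5), this number has expectation $O(Jme^{-\kappa^2t/3})$. With probability $1-o(1)$ it is therefore at most
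$$k=\lceil Jme^{-\kappa^2t/4}\rceil.$$

Put $f=g/\int g$ and $Z=\int\lambda_0\ge\Lambda$. We use the notation $\mathfrak H$ also for nonnegative functions that are not normalized.

The functions $\lambda$ and $\lambda^*$ differ only on cells without a hole. There they differ by at most $1$, and $\lambda\ge\Lambda$. Thus $\mathfrak H^2(\lambda,\lambda^*)\le J|\Gamma|/\Lambda$. Moreover $|\int g-Z|\le3$, so $\mathfrak H^2(g,Zf)\le9/\Lambda$. Hence
$$\mathfrak H^2(\lambda,Zf)\le CJ|\Gamma|/\Lambda.$$

Set
$$\iota=\varepsilon^2V/W^d,\qquad \nu=1/(L^2\iota),\qquad n=\lfloor\nu Z/2\rfloor.$$
The quantities $\iota$, $\nu$ and $k$, and the means and covariances of $g$, do not depend on $\Lambda$. We can therefore fix $C_1$ so large that $\Lambda\ge1/\iota$, $n\ge k$, every component lies in $\mathcal G_{1,d}(n)$, and
$$\nu\,\mathfrak H^2(\lambda,Zf)\le1/M.\tag{A.6}$$
Then $n\le N^{Ct}$ for a constant $C$, which is the constant in the theorem. In particular, $n$ is polynomial in $m$.

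**Step 4: an accurate estimate reveals the labels.** Suppose for now that a Poisson process of intensity $\nu\lambda$ is available. By (A.6), its law is within $M^{-1/2}$ in total variation of the Poisson process of intensity $\nu Zf$. The latter has at least $n$ points with probability $1-o(1)$. On that event, $n$ of them chosen at random are independent observations from $f$.

Run the estimator on these observations. For each $j$ and $p\in\mathcal A$, draw $x$ uniformly from the corresponding inner hole, and set
$$\hat F_j(p)=\operatorname{sign}\big(Z\hat f_n(x)-\lambda_0(x)\big),$$
breaking ties arbitrarily.

On the inner hole, $\lambda_0\asymp W^{-d}$ and $u_{j,p}\asymp\varepsilon W^{-d}$. A wrong sign therefore implies
$$\Big(\sqrt{Z\hat f_n(x)}-\sqrt{\lambda(x)}\Big)^2\ge\Big(\sqrt{\lambda_0(x)}-\sqrt{\lambda(x)}\Big)^2\ge c\,\varepsilon^2W^{-d}.$$
Each inner hole has volume $2^{-d}V$. When $f$ has at most $k$ components, (2.1) and (A.6) thus bound the expected number of wrong signs by
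$$\frac C\iota\,\mathbb E\,\mathfrak H^2(Z\hat f_n,\lambda)\le\frac C\iota\Big(\frac{Z\rho(n)k}{n}+\frac1{\nu M}\Big)\le CL^2\big(\rho(n)k+1\big)=o(Jm).$$

The index $j^*$ is independent of the tuples and of $(s_1,\dots,s_J)$. Hence the expected fraction of wrong signs in block $j^*$ is $o(1)$.

**Step 5: simulating the process.** The intensity $\nu\lambda$ is known except on the $m$ cells of block $j^*$ that contain holes. The known part can be sampled in polynomial time by thinning Gaussian samples. On the remaining cells we use a rejection kernel, following Brennan, Bresler and Huleihel (2018).

Fix one such cell and write $u=u_{j^*,p}$. Let $P_0$ and $P_\pm$ be the laws of the Poisson processes on the cell with intensities $\nu\lambda_0$ and $\nu(\lambda_0\pm u)$. The likelihood ratios $\mathcal L_\pm=dP_\pm/dP_0$ satisfy
$$\log\mathcal L_\pm=\sum_{X}\log\Big(1\pm\frac{u(X)}{\lambda_0(X)}\Big)\mp\nu\int u,$$
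where the sum is over the points of the process. We have $u/\lambda_0\le\varepsilon$. Splitting the cell into the hole and its complement gives
$$\nu\int u^2/\lambda_0\le\nu\,(C\iota+1/\Lambda)\le C/L^2.$$
Under each of $P_0$, $P_+$ and $P_-$, the variables $\log\mathcal L_\pm$ therefore have mean and variance $O(L^{-2})$ and jumps at most $2\varepsilon$. By Bernstein's inequality for Poisson sums, the event
$$\mathcal E=\{|\mathcal L_+-1|\le L^{-1/4}\text{ and }|\mathcal L_--1|\le L^{-1/4}\}$$
fails with probability at most $\eta=e^{-cL^{3/2}}$ under all three laws.

Given the label $y$ of the equation belonging to this cell, sample from the law whose $P_0$-density is proportional to
$$\pi_y=1_{\mathcal E}\Big(\frac{\mathcal L_++\mathcal L_-}{2}+y\,\frac{\mathcal L_+-\mathcal L_-}{2\beta}\Big).$$
On $\mathcal E$ we have $\pi_y=1+O(L^{-1/4})\in[0,2]$, and $\int\pi_y\,dP_0=1+O(\eta)$. So this law can be sampled by drawing from $P_0$ and accepting with probability $\pi_y/2$.

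In the planted case, the conditional mean of $y$ is $\beta F_{j^*}(p)$. The average of $\pi_y$ over the noise is therefore $1_{\mathcal E}\mathcal L_{F_{j^*}(p)}$. Given the tuples and secrets, the cells are independent. The simulated process is thus within $O(m\eta)=o(1)$ in total variation of the process used in Step 4.

**Step 6: the test.** Choose $i\le m$ uniformly, and accept if $\hat F_{j^*}(p(I_i))=y_i$.

In the planted case, the prediction equals the noiseless label with probability $1-o(1)$. The test accepts with probability at least $(1+\beta)/2-o(1)$.

In the null case, $y_i$ is uniform and independent of all other inputs. It affects only its own cell, and flipping it changes the law of that cell by $O(L^{-1/4})$ in total variation. The test accepts with probability at most $1/2+o(1)$.

The expected running time is polynomial in $m$. Stopping at a larger polynomial changes both probabilities by $o(1)$. ∎

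## Appendix B. Proofs of results in Section 3

### B.1. Proof of Proposition 3.1

Choose the nets behind (1.1) inside $\{f_G:G\in\mathcal P_k(n)\}$. The resulting $\hat f$ is then a Gaussian location mixture. Put $\rho=n^{-4}$ and
$$\hat T(x)=x+\frac{\nabla\hat f(x)}{\hat f(x)\vee\rho}.$$

We use Theorem E.1 of Saha and Guntuboyina (2020). It states that, for Gaussian location mixtures $f,g$ with identity covariance and $0<\rho\le(2\pi)^{-d/2}e^{-1/2}$,
$$\int\Big\|\frac{\nabla g}{g\vee\rho}-\frac{\nabla f}{f\vee\rho}\Big\|^2f\le Cd\max\Big\{\log^3\frac{(2\pi)^{-d/2}}{\rho},\ |\log\mathfrak H(f,g)|\Big\}\,\mathfrak H^2(f,g).$$
Take $g=\hat f$ and $f=f_G$. Treating the case $\mathfrak H\le1/n$ separately, (1.1) bounds the expectation of the right side by $Ck(\log n)^4/n$.

It remains to remove the truncation of $f_G$. The means and eigenvalues of its components are at most $n$, so
$$\mathbb P\{f_G(X)<\rho\}\le Cn^2\rho+\mathbb P\{\|X\|>3n\}\le Cn^{-2}.$$
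Also $\nabla f_G(X)/f_G(X)=-\mathbb E(Z\mid X)$ has bounded fourth moment. By Cauchy–Schwarz, the truncation contributes at most $C/n$. ∎

### B.2. Proof of Theorem 3.2

Use the construction of Section A.1, and rescale the observations by $\sqrt2L$. All component covariances then dominate $I_2$. The rescaled $g_F$ is therefore $f_G$ for some $G\in\mathcal P_k(n)$. The argument that the queries are uninformative is unchanged.

For a rule $T$, put $S(y)=\sqrt2L\,\{T(\sqrt2Ly)-\sqrt2Ly\}$. A change of variables gives
$$\mathfrak R(T,G)=\frac1{2L^2}\int\|S-\nabla\log g_F\|^2g_F.$$

Suppose this is at most $k^{1+c_*}/n$ for two patterns $F$ and $F'$. Both densities are at least $cW^{-2}$ on the cells of $\Gamma_0$. Hence
$$\frac1{W^2}\sum_{p\in\Gamma_0}\int_{Q_p}\Big\|\nabla\log\frac{g_F}{g_{F'}}\Big\|^2\le CL^2\,\frac{k^{1+c_*}}n.$$
Uniformly on $Q_p$,
$$\log(g_F/g_{F'})=\varepsilon\,(F(p)-F'(p))\,\psi_p+\text{constant}+O(\varepsilon^2).$$
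Apply the Poincaré inequality on the unit square to $\log(g_F/g_{F'})$, and then (A.1). This gives
$$\varepsilon^2L^{-2}\|F-F'\|_0^2\le CL^2k^{1+c_*}/n+C\varepsilon^4.$$
By (A.2), we obtain (A.3). The rest of Section A.1 applies without change. ∎

## Appendix C. Proof of the main approximation result

**Proof of Theorem 4.1.** Write $F=b+a$, put $\tilde\psi(x)=e^{-L^2\|x\|^2/2}$, and let
$$\tilde h(x)=\sum_{p\in\mathbb Z^d}b(p)\tilde\psi(x-p)+\sum_{p\in\Gamma}a(p)\tilde\psi(x-p).$$
On any cell, the bumps centred at other lattice points sum to $O(e^{-L^2/8})$. Hence $\varepsilon(\tilde h-h_F)$ is negligible on $\mathcal B$.

We first turn the sum involving $b$ into plane waves. By Poisson summation,
$$\sum_{p\in\mathbb Z^d}e^{i\langle\omega,p\rangle}\tilde\psi(x-p)=\frac{(2\pi)^{d/2}}{L^d}\sum_{\xi\in\omega+2\pi\mathbb Z^d}e^{-\|\xi\|^2/(2L^2)}e^{i\langle\xi,x\rangle}.$$
The terms with $\|\xi\|>L^2$ have negligible sum, and at most $L^{2d}$ terms remain. Taking real parts, we obtain, up to a uniformly negligible error,
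$$\varepsilon\sum_{p\in\mathbb Z^d}b(p)\tilde\psi(x-p)=\sum_{l\le\sigma L^{2d}}\alpha_l\,e^{-\|\xi_l\|^2/(2L^2)}\cos(\langle\xi_l,x\rangle+\vartheta_l).$$
Here $\|\xi_l\|\le L^2$, $\alpha_l\ge0$ and $\sum_l\alpha_l\le L^{2d}/M\le1/2$.

We next turn each wave into parallel slabs with nonnegative coefficients. For $0\le\xi\le L^2$, one-dimensional Poisson summation gives, uniformly in $z$ and $\vartheta$,
$$\frac1{L\sqrt{2\pi}}\sum_{y\in L^{-2}\mathbb Z}\big(1+\cos(\xi y+\vartheta)\big)e^{-L^2(z-y)^2/2}=1+e^{-\xi^2/(2L^2)}\cos(\xi z+\vartheta)+O(e^{-L^2}).$$
The error is this small because all aliased frequencies have absolute value at least $5L^2$.

Apply this identity with $\xi=\|\xi_l\|$, $\vartheta=\vartheta_l$ and $z=\langle e_l,x\rangle$, where $e_l$ is a unit vector with $\xi_l=\|\xi_l\|e_l$. Let $S_l(x)$ be the left side restricted to $|y|\le2\sqrt d\,M$. The omitted terms are nonnegative everywhere and negligible on $\mathcal B$.

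Define
$$g(x)=\phi_d(x;0,W^2I_d)\Big[c_0-\sum_l\alpha_l+\sum_l\alpha_lS_l(x)+\varepsilon\sum_{p\in\Gamma}a(p)\tilde\psi(x-p)\Big].$$
After expanding the $S_l$, every term is a nonnegative multiple of a Gaussian density. Its precision matrix is $W^{-2}I_d$, $W^{-2}I_d+L^2e_le_l^\top$ or $(W^{-2}+L^2)I_d$. Its mean is a multiple of $0$, $ye_l$ or $p$ by a factor in $[0,1]$. The number of terms is at most
$$1+\tau+\sigma L^{2d}(4\sqrt d\,ML^2+1)\le1+\tau+\sigma ML^{2d+3}.$$

The bracket is bounded on $\mathbb R^d$. On $\mathcal B$, it equals $c_0+\varepsilon h_F\ge1/4$ up to a negligible error. Finally, $N(0,W^2I_d)$ gives mass at most $2de^{-L^2/2}$ to $\mathcal B^c$. Both approximation claims follow. ∎

## Appendix D. Auxiliary results

### D.1. Proof of Lemma 4.2

**Construction.** Let $r=\lceil20L\rceil$, and draw $\omega_1,\dots,\omega_r$ independently and uniformly from $[0,2\pi]^2$. For $p\ne p'$, Hoeffding's inequality gives
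$$\mathbb P\Big\{\frac1r\sum_j\cos\langle\omega_j,p-p'\rangle>\frac12\Big\}\le e^{-r/8}\le M^{-5/2}.$$
There are at most $(4M+1)^2$ differences $p-p'$. We can therefore fix frequencies for which none of these events occurs.

For $\theta$ in the torus $\mathbb T^r$, let $\chi(\theta)=r^{-1/2}(\cos\theta_j,\sin\theta_j)_{j\le r}$. Let $\chi_p$ be its value at $\theta_j=\langle\omega_j,p\rangle$. The $\chi_p$ are unit vectors at mutual distance at least $1$.

Let $H$ be a $2r\times2r$ matrix of independent standard normals. Put $v=1536L$ and
$$U(p)=\sqrt v\,\chi_p^\top H\chi_p\sim N(0,v).$$

Fix $\alpha\in(0,1)$ so small that $4\alpha\log(23e/\alpha)\le1/2$. Let $D\in[\alpha L,2\alpha L]$ be a multiple of $4$. The Taylor polynomial $P$ of the cosine of degree $D-2$ satisfies
$$0\le\cos u-P(u)\le u^D/D!\qquad\text{for all real }u.$$
With $\kappa=\alpha e^{-1-2/\alpha}$, define
$$b=P(U),\qquad T=\{p\in\Gamma:|U(p)|>\kappa L\},\qquad F=b+(\cos U-b)1_T.$$
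Off $T$, the Taylor error is at most $(e\kappa L/D)^D\le M^{-2}$. Thus
$$\sup_\Gamma|F-\cos U|\le M^{-2}.\tag{D.1}$$

**Part 1.** The function $P(\sqrt v\,\chi(\theta)^\top H\chi(\theta))$ is a polynomial of degree at most $2D$ in the $2r$ functions $e^{\pm i\theta_j}$. The size of $b$ is therefore at most
$$\binom{2r+2D}{2D}\le(23e/\alpha)^{4\alpha L}\le M^{1/2}.$$

With probability $1-o(1)$, $\|H\|_{\rm op}\le3\sqrt{2r}$. The argument of $P$ is then $O(L)$ on the whole torus. Since $|P(u)|\le e^{|u|}$, all Fourier coefficients are at most $M^C$. Hence the weight of $b$ and the nonnegative function $\cos U-b$ are at most $M^A$, for an absolute constant $A$.

Put $c_1=\kappa^2/9216$. The Gaussian tail bound gives $\mathbb E|T|\le2|\Gamma|M^{-3c_1}$. So $|T|\le M^{2-2c_1}$ with probability $1-o(1)$.

The variable $\|\cos U\|_0^2$ lies in $[0,1]$ and has mean at least $1/2$. It is therefore at least $1/9$ with probability at least $7/16$. With (D.1), this proves part 1.

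**Part 2.** Fix an integer $q\ge1$. For $\mathbf p\in\Gamma^q$, write $z_{\mathbf p}=\prod_iz_{p_i}$ and $\Sigma_{\mathbf p}=\sum_i\chi_{p_i}\chi_{p_i}^\top$. The Gaussian characteristic function gives
$$\mathbb E\Big|\sum_pz_pe^{iU(p)}\Big|^{2q}=\sum_{\mathbf p,\mathbf p'}z_{\mathbf p}z_{\mathbf p'}\exp\Big\{-\frac v2\|\Sigma_{\mathbf p}-\Sigma_{\mathbf p'}\|_{\rm Fr}^2\Big\},$$
where $\|\cdot\|_{\rm Fr}$ is the Frobenius norm. The matrix of this quadratic form is symmetric with nonnegative entries. Its operator norm is thus at most its largest row sum.

Fix $\mathbf p$. Let $\mathcal V$ be the span of $\chi_{p_1},\dots,\chi_{p_q}$, and let $\Pi$ be the orthogonal projection onto $\mathcal V^\perp$. Then
$$\|\Sigma_{\mathbf p}-\Sigma_{\mathbf p'}\|_{\rm Fr}^2\ge\|\Pi\Sigma_{\mathbf p'}\Pi\|_{\rm Fr}^2\ge\sum_i\|\Pi\chi_{p_i'}\|^4.$$
So the row sum is at most $\big(\sum_pe^{-v\|\Pi\chi_p\|^4/2}\big)^q$.

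The vectors with $\|\Pi\chi_p\|\le1/4$ project to a $1/2$-separated subset of the unit ball of $\mathcal V$. There are at most $5^q$ of them. Every other vector contributes at most $e^{-v/512}=M^{-3}$, and $|\Gamma|\le M^3$. Therefore
$$\mathbb E|\langle z,\cos U\rangle|^{2q}\le(5^q+1)^q\|z\|^{2q}\le6^{q^2}\|z\|^{2q}.$$

Take $\lambda=M^{c_1/4}/2$ and $q=\lfloor\log\lambda/\log6\rfloor$. By Markov's inequality,
$$\mathbb P\{|\langle z,\cos U\rangle|>\lambda\|z\|\}\le\lambda^{-q}\le e^{-c_2L^2}.$$
By (D.1), $|\langle z,F-\cos U\rangle|\le\|z\|$. This proves part 2. ∎

### D.2. Proof of Lemma 4.3

Let $\varpi(u)=\prod_{l\in\mathcal I}(u-l)/D!$. This is a nonzero integer at every integer outside $\mathcal I$. Let $P_0$ be the polynomial of degree less than $D$ that interpolates $(-1)^u$ on $\mathcal I$. For integers $u\notin\mathcal I$, Lagrange's formula gives
$$|P_0(u)|\le|\varpi(u)|\sum_{i=0}^{D-1}\frac{D!}{i!\,(D-1-i)!}=D2^{D-1}|\varpi(u)|.$$
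Hence $P=P_0-4^D\varpi^2$ equals $(-1)^u$ on $\mathcal I$ and is at most $-1$ at all other integers.

Take $b=P(U)$. Since $\deg P\le2D$, its size is at most $(R+1)^{2D}$. Weight is submultiplicative, and each factor $U-l$ has weight at most $3R$. So $b$ has weight at most $D(3R)^{D-1}+4^D(3R)^{2D}\le(8R)^{2D}$. ∎

### D.3. Proof of Lemma 4.4

Put $y=20wL$. Choose a prime $q$ uniformly from $[y,2y]$. For large $y$, there are at least $y/(3\log y)$ such primes. Choose $\xi\in\mathbb Z_q^2$ and $\vartheta\in\mathbb Z_q$ uniformly, and let
$$E=\{p\in\mathbb Z^2:\langle\xi,p\rangle\equiv\vartheta\pmod q\}.$$
The probability that $p\in E$ does not depend on $p$ and lies in $[1/(2y),1/y]$.

Distinct $p,p'\in\Gamma$ are congruent modulo at most $\log(2M)/\log y$ of the primes. For every other prime, their memberships in $E$ are independent. Hence
$$\mathbb P\{p,p'\in E\}\le5L/y^2.$$

Let $S\subset\Gamma$ have $j\le w$ points. Then
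$$\mathbb P\{|S\cap E|=1\}\ge\frac j{2y}-\frac{5j^2L}{y^2}\ge\frac j{4y},\qquad \mathbb P\{S\cap E\ne\emptyset\}\le\frac jy\le\frac12.$$
It follows that $0\le\mathbb E(-1)^{|S\cap E|}\le1-j/(2y)$.

Take $t=\lceil6yL\rceil$ independent copies $E_1,\dots,E_t$. Put $U=\sum_i1_{E_i}$ and $F=(-1)^U$. By independence,
$$0\le\mathbb E\prod_{p\in S}F(p)\le e^{-tj/(2y)}\le M^{-3j}.$$
This proves part 2.

Each $1_{E_i}$ is a trigonometric sum of size at most $2y$ and weight $1$. Apply Lemma 4.3 with $R=2yt$ and $D=\lfloor L/(4\log(8R))\rfloor$, centring $\mathcal I$ as nearly as possible at $\mathbb EU(p)$. The resulting $b$ has size and weight at most $M^{1/2}$. Moreover $0\le F-b\le M$, and $F=b$ wherever $U\in\mathcal I$.

Since $R$ is at most a fixed power of $L$, we have $cL/\log L\le D\le L$. Each $U(p)$ is binomial with mean at most $7L$. Bernstein's inequality gives
$$\mathbb P\{U(p)\notin\mathcal I\}\le2e^{-cD^2/L}.$$
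Summing over $\Gamma$ proves part 1. ∎
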